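# The exact Wasserstein asymptotics of the circular law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu_n$ be the empirical spectral measure of a normalized $n\times n$ matrix with i.i.d. real or complex entries having all moments, and let $\nu$ be the circular law. We prove that $\sqrt n\,W_p(\mu_n,\nu)$ converges for every $1\le p<\infty$. The limit is a positive constant that does not depend on the distribution of the entries.

## 1. Introduction

Let $\zeta$ be a random variable with $\mathbb E\zeta=0$, $\mathbb E|\zeta|^2=1$ and all moments finite. We assume that $\zeta$ is either real, or has independent real and imaginary parts of variance $1/2$. Thus $\theta=\mathbb E\zeta^2$ equals $1$ or $0$ respectively.

Let $X$ be the $n\times n$ matrix with independent entries distributed as $\zeta/\sqrt n$, let $\lambda_1,\dots,\lambda_n$ be its eigenvalues, and put $\mu_n=\frac1n\sum\delta_{\lambda_i}$. Let $\nu$ be the uniform probability measure on the closed unit disc $\mathbb D$. We write $W_p$ for the $p$-Wasserstein distance between finite measures of equal mass.

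### Previous results

For the complex Ginibre ensemble, Meckes and Meckes [MM] proved
$$\mathbb EW_p(\mu_n,\nu)\le C\max\big\{\sqrt p\,n^{-1/4},\ (n^{-1}\log n)^{1/(2p)}\big\},$$
together with similar almost sure bounds. Chafaï, Hardy and Maïda [CHM] obtained $W_1=O(\sqrt{\log n/n})$ almost surely. The optimal order $n^{-1/2}$ in expectation was obtained by Jalowy [J] for $W_1$ and by Prod'homme [Pr] for $W_2$. See [GA] for random normal matrices. Butez, Dallaporta and García-Zelada [BDG] proved bounds of optimal order, for all finite $p$, on the distance between a hyperuniform determinantal process in a square and its mean.

For general entries, O'Rourke and Williams [OW] proved $W_1\le n^{-1/4+o(1)}$. The best bound I know of is Jalowy's [J]:
$$W_p(\mu_n,\nu)\le n^{-1/(2p)+\varepsilon}\qquad(p=1\text{ or }p\ge2)$$
with overwhelming probability. He conjectured that the optimal order is $n^{-1/2}$ for every $p$. Cipolloni, Erdős and Kolupaiev [CEK] recently proved that these eigenvalues are hyperuniform.

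### New results

Let $\mathcal N$ be the space of locally finite counting measures on $\mathbb C$, with the vague topology. Write $\omega-x$ for the translate of $\omega$ by $-x$, and $\omega(g)=\int g\,d\omega$. Let $\mathcal G$ be the infinite Ginibre process. It has intensity $\mathsf m=\mathrm{Leb}/\pi$, is invariant under rigid motions, and is ergodic under translations.

A probability kernel $\sigma$ from $\mathcal N$ to $\mathbb C$ transports $\mathsf m$ to the measure
$$\omega^\sigma(g)=\iint g(x+v)\,\sigma_{\omega-x}(dv)\,\mathsf m(dx).$$
Call $\sigma$ *balanced* if $\mathcal G^\sigma=\mathcal G$ almost surely. In the spirit of Huesmann and Sturm [HS], define
$$c_p=\inf_{\sigma\text{ balanced}}\Big(\mathbb E\int|v|^p\,\sigma_{\mathcal G}(dv)\Big)^{1/p}.$$

**Theorem 1.** *For every $1\le p<\infty$ we have $0<c_p<\infty$, and*
$$\sqrt n\,W_p(\mu_n,\nu)\longrightarrow c_p\qquad\text{in }L^q(\mathbb P)\text{ for every }q<\infty .$$
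*For the complex Ginibre ensemble the convergence also holds almost surely.*

In particular $\mathbb EW_p(\mu_n,\nu)\sim c_pn^{-1/2}$, with the same constant for complex Gaussian entries as for random signs. To my knowledge, three things are new:

- The order $n^{-1/2}$ holds for general entries and all finite $p$, which proves Jalowy's conjecture for these ensembles. For general entries this is new even when $p=1$.
- The limit exists, which is new even for the Ginibre ensemble.
- The limit is universal.

The range of $p$ is best possible. A balanced kernel $\sigma_{\mathcal G}$ is supported on $\mathcal G$, so $c_p\ge\|\operatorname{dist}(0,\mathcal G)\|_{L^p}>0$. Since $\mathcal G$ has arbitrarily large holes, $c_p\to\infty$ as $p\to\infty$, and hence $\sqrt n\,W_\infty\to\infty$ in probability. I do not obtain a closed formula for $c_p$.

The main step is a bound on the electric field of the eigenvalues, with no loss of a factor $n^\varepsilon$. Put
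$$u(z)=2n\int\log|z-w|\,d(\mu_n-\nu)(w),\qquad\text{so that}\quad\Delta u=4\pi n(\mu_n-\nu).$$
On $\mathbb D$ we have $u(z)=\log|\det(X-z)|^2+n(1-|z|^2)$. Fix a smooth radial probability density $\chi$ supported in $\frac12\mathbb D$, and let $\phi=\chi*\chi$. Write $\phi_r(z)=r^{-2}\phi(z/r)$, and likewise $\chi_r$.

**Theorem 2.** *For every integer $k\ge1$ there are $\delta\in(0,\frac1{100})$ and $C_k$ with the following property. Let $\Omega=\{z:|z|\le1-n^{-\delta},\ |\operatorname{Im}z|\ge n^{-\delta}\}$. Then for every fixed $\ell\ge1$,*
$$\limsup_{n\to\infty}\ \sup_{z_0\in\Omega}\big\|n^{-1/2}\nabla(u*\phi_{\ell/\sqrt n})(z_0)\big\|_{L^{2k}(\mathbb P)}\le C_k\,\ell^{-1/3}.$$

We prove Theorem 2 by loop equations at the microscopic scale. Loop equations gave optimal local laws for $\beta$-ensembles in [BMP], and approximate microscopic loop equations for Wigner matrices appear in [BH]. Here we use a combination of two loop equations in which the leading fluctuations cancel, and a sign-flip argument that removes the third cumulants.

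Passing from fields to transport follows the PDE approach of [AST, Pe, J]. To identify the limit we use subadditivity, as in [GT], and empirical fields, as in [LS].

## 2. Results used

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-D})$ for every $D$. We write $Z\prec a$ if $|Z|\le n^\varepsilon a$ w.o.p. for every $\varepsilon>0$, uniformly in the parameters. Such bounds pass to expectations when $\mathbb E|Z|^2$ is polynomially bounded in $n$. This will be so whenever we take expectations.

Let
$$\mathcal H_z=\begin{pmatrix}0&X-z\\(X-z)^*&0\end{pmatrix},\qquad G_z(\eta)=(\mathcal H_z-i\eta)^{-1}.$$
Traces are unnormalized. In (A) and (E), $\delta>0$ is small and fixed, $|z|,|w|\le1-\frac12n^{-\delta}$, and $\eta,\eta'\in[\eta_*,n^{-\delta}]$, where $\eta_*=n^{-1+2\delta}$.

**(A) Local law** [AEK1; AEK2, Theorem 5.2]. All entries of $G_z(\eta)$ are $\prec1$. This does not require identically distributed entries, so it remains true after deterministic sign changes of entries of $X$.

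**(B) Spectral radius** [AEK2, Theorem 2.1]. The spectral radius $\varrho$ satisfies $(\varrho-1)_+\prec n^{-1/2}$.

**(C) Logarithmic potential** [GJ, Proposition 1.1; see also J, Section 2]. We have $u(z)\prec1$ for $|z|\le3$.

**(D) Least singular value** [TV, Theorem 2.1]. For every $D$ there is $D'$ such that $\mathbb P(s_{\min}(X-z)\le n^{-D'})=O(n^{-D})$, uniformly for $|z|\le1$.

**(E) Two-resolvent local law** [CEX, Section 3]. We have $\operatorname{tr}\big(\operatorname{Im}G_z(\eta)\operatorname{Im}G_w(\eta')\big)\prec n|z-w|^{-2}$. We need this only for real matrices.

**(F) Bulk universality** ([MO] in the complex case, [O, DY] in the real case). For fixed non-real $z$ with $|z|<1$, the correlation functions of $\sum_i\delta_{\sqrt n(\lambda_i-z)}$ converge to those of $\mathcal G$ against smooth compactly supported functions. By the method of moments, this process converges in law to $\mathcal G$.

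Since $\log|\cdot|$ is locally in every $L^q$, we have $\|u\|_{L^{2q}(3\mathbb D)}\le C_qn(1+\|X\|)$. With (C) and Cauchy–Schwarz, this gives $\mathbb E\int_{3\mathbb D}|u|^q=O(n^\varepsilon)$ for all $q$ and $\varepsilon$. Hence
$$\|u\|_{L^q(3\mathbb D)}\prec1\qquad(1\le q<\infty).\tag{1}$$

## 3. Proof of Theorem 2

Fix $k$ and $\ell$. Let $z_0\in\Omega$, $r=\ell/\sqrt n$ and $\kappa=1-|z_0|^2\ge n^{-\delta}$. Throughout this section,
$$z,w\in D(z_0,2r),\qquad n^{-1-\delta}\le\eta\le n^{-1+\delta},\qquad t=\eta^2 .$$
The average over $z\in D(z_0,r)$ is written $\langle\cdot\rangle$. The average over both $z,w\in D(z_0,r)$ is written $\langle\!\langle\cdot\rangle\!\rangle$.

The notation $Z=O_*(n^a)$ means $Z\prec n^{a+C\delta}$, where $C$ depends only on $k$. We take $\delta=\delta(k)$ so small that $C\delta<1/10$ for each of the finitely many constants $C$ that occur. All estimates are uniform in $z_0$ and $\eta$. Constants written $C$ or $C_k$ do not depend on $\ell$.

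### 3.1. Algebra

Put $Y=X-z$ and define
$$B=Y^*(YY^*+t)^{-1},\qquad P=1-YB,\qquad Q=1-BY,\qquad A=Y^*B,$$
$$M=\operatorname{tr}P=\operatorname{tr}Q,\qquad S=\operatorname{tr}B+n\bar z,\qquad u_\eta(z)=\log\det(YY^*+t)+n(1-|z|^2).$$
A subscript indicates the value of $z$ when needed. We have $P=t(YY^*+t)^{-1}$, $Q=t(Y^*Y+t)^{-1}$, and
$$G=\begin{pmatrix}iP/\eta&B^*\\B&iQ/\eta\end{pmatrix},\qquad PY=YQ=tB^*,\qquad tB^*B=P(1-P).$$
In particular $\|B\|\le1/\eta$ and $\|B\|_{HS}^2\le M/t$.

We regard all these as functions of a complex matrix $X$, even when $\zeta$ is real. Their differentials are
$$\begin{aligned}dB&=-B\,dX\,B+t^{-1}Q\,dX^*P,\\ dP&=-P\,dX\,B-B^*dX^*P,\\ du_\eta&=\operatorname{tr}(B\,dX)+\operatorname{tr}(B^*dX^*).\end{aligned}\tag{2}$$
Also $\partial_zu_\eta=-S$ and $\partial_z\partial_{\bar z}u_\eta=t^{-1}\operatorname{tr}(QP)-n\ge-n$.

Let $s_i$ be the singular values of $Y$. The inequality $\log(1+x)\le\frac x{1+x}(1+\log(1+x))$ gives
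$$0\le u_\eta-u=\sum_i\log(1+t/s_i^2)\le M\big(1+\log(1+t/s_{\min}^2)\big).\tag{3}$$

Inserting $z-w=Y_w-Y_z$ between two factors gives, for arbitrary $z$ and $w$,
$$\begin{aligned}(z-w)B_wB_z&=(1-Q_w)B_z-B_w(1-P_z),\\(z-w)B_zQ_w&=tB_zB_w^*-(1-Q_z)Q_w,\\(z-w)P_zB_w&=P_z(1-P_w)-tB_z^*B_w,\\(z-w)P_zQ_w&=t(P_zB_w^*-B_z^*Q_w).\end{aligned}\tag{4}$$
The right sides of the second and third identities have traces $O(M_z+M_w)$. Substitute these bounds in the trace of the first identity. When $|z-w|^2\le t$, use the Hilbert–Schmidt bound instead. The result is
$$|\operatorname{tr}B_wB_z|\le n+\frac{|S_z|+|S_w|}{|z-w|}+\frac{C(M_z+M_w)}{|z-w|^2+t}.\tag{5}$$
Finally, $Y_z^*=Y_w^*+\bar w-\bar z$ gives
$$\operatorname{tr}(B_w^*A_z)=(\bar w-\bar z)\operatorname{tr}(B_w^*B_z)+\operatorname{tr}\big((1-P_w)B_z\big).\tag{6}$$

### 3.2. A priori bounds

A *variant* of $X$ is obtained in two steps. First change the signs of a deterministic set of entries lying in one row and one column. Then multiply one entry by some $s\in[-1,1]$.

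Call a smooth function of $X$ *tame* if it and its partial derivatives up to order five are $O_*(1)$ at all variants, with the supremum over $s$ included, and are bounded everywhere by a power of $n+\|X\|$.

**Lemma 3.** *The entries of $G$ and $A$, and the functions $M$ and $u_\eta(z)$, are tame. Moreover,*
$$\langle|S|^2\rangle=O_*(n).\tag{7}$$

*Proof.* First consider $X$, or $X$ with some signs changed. The function $\eta\operatorname{Im}G_{\alpha\alpha}(\eta)$ is increasing, and
$$|\partial_\eta G_{\alpha\beta}|\le\eta^{-1}(\operatorname{Im}G_{\alpha\alpha}\operatorname{Im}G_{\beta\beta})^{1/2}.$$
So (A) at $\eta_*$ gives $G_{\alpha\beta}(\eta)\prec n^{3\delta}$.

Let $T=(0\ \ X^*)\,G$, so that $T_{a\beta}=\sum_c\bar X_{ca}G_{n+c,\beta}$. Let a prime denote the effect of multiplying $X_{ca}$ by $s$. We have $X_{ca}\prec n^{-1/2}$ and $G'=G+G(\mathcal H-\mathcal H')G'$. It follows that $G'_{\alpha\beta}\prec n^{3\delta}$ and
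$$G'_{\alpha\beta}-G_{\alpha\beta}\prec n^{-1/2+6\delta},\qquad T'_{b\beta}-T_{b\beta}\prec n^{-1/2+3\delta}\big(1+|T_{bc}|+|T_{b,n+a}|\big).\tag{8}$$

Take $s=0$, fix $j\ge1$, and put $\Phi_c=G_{n+c,\beta}T_{a\beta}^{j-1}\bar T_{a\beta}^{\,j}$. Since $\Phi_c'$ is independent of $X_{ca}$,
$$\mathbb E|T_{a\beta}|^{2j}=\sum_c\mathbb E\,\bar X_{ca}(\Phi_c-\Phi_c').$$
By (8) and Hölder's inequality, $m=\max_{a,\beta}\|T_{a\beta}\|_{2j}$ satisfies $m^{2j}\le n^{7\delta}(1+m)^{2j-1}$ for large $n$. As $j$ is arbitrary, $T_{a\beta}\prec n^{7\delta}$. By (8), this extends to all variants.

Derivatives of entries of $G$ and $T$ are polynomials in such entries, with a bounded number of terms. Hence the entries of $G$ and of $A=X^*B-\bar zB$ are tame, and so is $M=\frac\eta2\operatorname{Im}\operatorname{tr}G$.

The first derivatives of $u_\eta$ in $X$ are entries of $G$. Its value at $X$ is $O_*(1)$ by (3), (C) and (D). A variant differs from $X$ by a matrix of rank at most three. By interlacing of singular values, this changes $u_\eta$ by $O(\log n)$ w.o.p. So $u_\eta(z)$ is tame.

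All these bounds hold simultaneously in $z$ by a net argument, since the Lipschitz constants are polynomially bounded.

For (7), put $h=u_\eta+n|z-z_0|^2+\sup_{D(z_0,2r)}|u_\eta|$. On $D(z_0,2r)$ this function is nonnegative, subharmonic and $O_*(1)$. Caccioppoli's inequality gives
$$\int_{D(z_0,r)}|\nabla h|^2\le Cr^{-2}\int_{D(z_0,2r)}h^2=O_*(1).$$
Since $|S|\le|\nabla h|+nr$ on $D(z_0,r)$, (7) follows. ∎

In particular, $\operatorname{tr}B$, $S$ and the last term of (6) are $O_*(n)$. Averaging (5) and using (7),
$$\langle\!\langle|\operatorname{tr}B_wB_z|\rangle\!\rangle\le n+Cr^{-1}\langle|S|\rangle+Cr^{-2}(\log n)\langle M\rangle=O_*(n).\tag{9}$$

The next lemma controls every additional term that appears for real matrices.

**Lemma 4.** *If $X$ is real, each of the following is $O_*(n)$:*
$$\operatorname{tr}(B_w^TB_z),\quad\operatorname{tr}(B_w^TB_zP_z),\quad\operatorname{tr}(B_w^TA_z),\quad\operatorname{tr}(B_w^*B_z^T),\quad t^{-1}\operatorname{tr}(Q_zP_z^T).$$

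*Proof.* We have $B_w^T=B_{\bar w}^*$, $P_z^T=P_{\bar z}$, $M_{\bar z}=M_z$, $|S_{\bar z}|=|S_z|$ and $|z-\bar w|\ge n^{-\delta}$.

Let $s_i,\mathbf u_i,\mathbf v_i$ be the singular values and unit singular vectors of $Y_z$, and use primes for those of $Y_{\bar w}$. With $g(s)=s/(s^2+t)$, each of the first two traces has modulus at most
$$\sum_{i,j}g(s_i)g(s_j')\big(|\mathbf u_i^*\mathbf u_j'|^2+|\mathbf v_i^*\mathbf v_j'|^2\big).$$
Let $\eta'$ run over the numbers $2^j\eta_*\le n^{-\delta}$, $j\ge0$. Then $g(s)\le3n^{3\delta}\big(1+\sum_{\eta'}\frac{\eta'}{s^2+\eta'^2}\big)$. The sum above is therefore at most
$$9n^{6\delta}\operatorname{tr}\Big[\Big(1+\sum_{\eta'}\operatorname{Im}G_z(\eta')\Big)\Big(1+\sum_{\eta'}\operatorname{Im}G_{\bar w}(\eta')\Big)\Big],$$
which is $O_*(n)$ by (A) and (E).

The third bound now follows from (6). The fourth follows from (5) for the pair $(w,\bar z)$. The fifth follows from the last identity in (4) for the pair $(\bar z,z)$. ∎

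### 3.3. Integration by parts

Let $\partial_{ab}$ and $\bar\partial_{ab}$ be the Wirtinger derivatives in $X_{ab}$.

**Lemma 5.** *Let $V(X)$ be a matrix with tame entries such that $V(\Sigma X\Sigma)=\Sigma V(X)\Sigma$ for every diagonal sign matrix $\Sigma$. Then*
$$n\,\mathbb E\operatorname{tr}(XV)=\mathbb E\sum_{a,b}(\bar\partial_{ab}+\theta\partial_{ab})V_{ba}+O_*(n),$$
$$n\,\mathbb E\operatorname{tr}(X^*V)=\mathbb E\sum_{a,b}(\partial_{ab}+\theta\bar\partial_{ab})V_{ab}+O_*(n).$$

*Proof.* Taylor expansion in $X_{ab}$ gives
$$\mathbb EX_{ab}V_{ba}=n^{-1}\mathbb E(\bar\partial_{ab}+\theta\partial_{ab})V_{ba}+n^{-3/2}\,\mathbb E\Phi_{ab}+O_*(n^{-2}).$$
Here $\Phi_{ab}$ is a linear combination of the second derivatives of $V_{ba}$ in $X_{ab}$, with coefficients given by the third moments of $\zeta$.

Suppose $a\ne b$, and let $\Sigma$ have a single $-1$, in position $a$. Conjugation by $\Sigma$ changes the signs of both $V_{ba}$ and $X_{ab}$. Therefore
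$$\Phi_{ab}(\Sigma X\Sigma)=-\Phi_{ab}(X).$$
Pass from $X$ to $\Sigma X\Sigma$ by changing $2(n-1)$ signs one at a time, as in Lindeberg's method. The variables $\zeta$ and $-\zeta$ have the same moments up to order two. So, by Taylor expansion and tameness, each step changes $\mathbb E\Phi_{ab}$ by $O_*(n^{-3/2})$. Consequently $2\,\mathbb E\Phi_{ab}=O_*(n^{-1/2})$.

For $a=b$, use $\Phi_{aa}=O_*(1)$. Summing over $a,b$ and multiplying by $n$ proves the first formula. The second is proved in the same way. ∎

For a matrix $V$, let $D_V=\sum V_{ab}\partial_{ab}$ and $\bar D_V=\sum V_{ba}\bar\partial_{ab}$. In (2), these correspond to $(dX,dX^*)=(V,0)$ and $(0,V)$ respectively.

Let $f$ be a tame function that is invariant under unitary conjugation of $X$. Apply Lemma 5 to $fB$ and $fA$. By (2),
$$\sum\bar\partial_{ab}B_{ba}=\frac{M^2}t,\qquad\sum\bar\partial_{ab}A_{ba}=(n+M)\operatorname{tr}B,\qquad\sum\partial_{ab}B_{ab}=-(\operatorname{tr}B)^2.$$
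The corresponding sums with coefficient $\theta$ are $-\operatorname{tr}(B^TB)$, $-\operatorname{tr}(B^TA)$ and $t^{-1}\operatorname{tr}(QP^T)$. When $\theta=1$ they are $O_*(n)$ by Lemma 4. Thus, up to errors $O_*(n)$,
$$n\,\mathbb E[f\operatorname{tr}XB]=\mathbb E\big[t^{-1}M^2f+\bar D_Bf+\theta D_{B^T}f\big],\tag{10}$$
$$n\,\mathbb E[f\operatorname{tr}XA]=\mathbb E\big[nf\operatorname{tr}B+\bar D_Af+\theta D_{A^T}f\big],\tag{11}$$
$$n\,\mathbb E[f\operatorname{tr}X^*B]=\mathbb E\big[-f(\operatorname{tr}B)^2+D_Bf+\theta\bar D_{B^T}f\big].\tag{12}$$

### 3.4. The cost of regularization

Write $\eta=y/(n\sqrt\kappa)$, where $n^{-\delta}\le y\le K:=\ell^{2/3}$. For large $n$, these values of $\eta$ lie in the permitted range.

**Lemma 6.** *For $y=K$ and large $n$, both $\mathbb E\langle M^{2k}\rangle$ and $\mathbb E\langle(u_\eta-u)^{2k}\rangle$ are at most $C_kK^{2k}$.*

*Proof.* Take $f=M^j$ in (10), with $0\le j\le2k$. We have
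$$\operatorname{tr}XB=n(1-|z|^2)-M+zS,\qquad-t\bar D_BM=\operatorname{tr}P^2(1-P)\in[0,M].$$
Also $\theta D_{B^T}M=-\theta\operatorname{tr}(B^TBP)=O_*(n)$ by Lemma 4.

Multiply (10) by $t$ and average over $z$, using (7) and $1-|z|^2=\kappa+O(r)$. The moments $m_j=\mathbb E\langle M^j\rangle$ then satisfy
$$m_{j+2}\le(y^2+j)\,m_j+O_*(n^{-1/2}).$$
The error is at most $n^{-2\delta}\le y^2$. Starting from $m_0=1$, we get
$$m_{2k}\le C_k(y^2+y^{2k})\qquad(n^{-\delta}\le y\le K).\tag{13}$$
This proves the first claim.

For the second, use the norm $(\mathbb E\langle|\cdot|^{2k}\rangle)^{1/2k}$. Let $\eta_0$ correspond to $y=n^{-\delta}$. Since $\eta\,\partial_\eta u_\eta=2M$, Minkowski's inequality and (13) bound the norm of $u_\eta-u_{\eta_0}$ by
$$C_k\int_0^K(y^{1/k}+y)\,\frac{dy}y\le C_kK.$$
By (3) and (D), for each $z$ we have $u_{\eta_0}-u\le C_D(\log n)M(\eta_0)$ outside an event of probability $O(n^{-D})$. For large $D$, these events contribute $o(1)$ by Cauchy–Schwarz, because $\mathbb E\langle|u_{\eta_0}-u|^{4k}\rangle$ is polynomially bounded. So by (13), the norm of $u_{\eta_0}-u$ is $O(n^{-\delta/k}\log n)+o(1)$. ∎

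### 3.5. The field

Now fix $y=K$, so that $n^2\kappa t=K^2$. From $X=Y+z$, $BY=1-Q$ and $QY^*=tB$ we get the identity
$$\operatorname{tr}XA-z\operatorname{tr}X^*B=\operatorname{tr}X^*-n\bar z-(t+|z|^2)\operatorname{tr}B.$$
Subtract $z$ times (12) from (11). The terms $n\operatorname{tr}X^*$ and $nt\operatorname{tr}B$ are $O_*(n)$. The other terms multiplying $f$ combine to
$$z(\operatorname{tr}B)^2+n(1+|z|^2)\operatorname{tr}B+n^2\bar z=n(1-|z|^2)S+zS^2.$$
Hence
$$\mathbb E\big[\big(n(1-|z|^2)S+zS^2\big)f\big]=-\mathbb E\,\mathcal D_zf+O_*(n),\tag{14}$$
where
$$\mathcal D_z=\bar D_{A_z}-zD_{B_z}+\theta\big(D_{A_z^T}-z\bar D_{B_z^T}\big).$$

The purpose of this combination is that $\mathcal D_z$ acts weakly on $u_\eta(w)$ when $w$ is near $z$. Indeed, by (2),
$$\mathcal D_zu_\eta(w)=\operatorname{tr}(B_w^*A_z)-z\operatorname{tr}(B_wB_z)+\theta\big(\operatorname{tr}(B_w^TA_z)-z\operatorname{tr}(B_w^*B_z^T)\big).$$
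Apply (6) with $|\operatorname{tr}B_w^*B_z|\le t^{-1}\sqrt{M_wM_z}$ to the first term, (9) to the second, and Lemma 4 to the rest. This gives
$$\langle\!\langle|\mathcal D_zu_\eta(w)|\rangle\!\rangle\le2r\,t^{-1}\langle M\rangle+O_*(n).\tag{15}$$

Let $\varphi=\phi_r(\cdot-z_0)$ and
$$F=n^{-1/2}\int\varphi\,S=n^{-1/2}\int(\partial_w\varphi)\,u_\eta .$$
Since $|\nabla\varphi|\le Cr^{-3}$, the function $F$ is tame, and (15) gives
$$\int\varphi(z)\big(|\mathcal D_zF|+|\mathcal D_z\bar F|\big)\,d^2z\le Cn^{-1/2}t^{-1}\langle M\rangle+O_*(n).$$

Take $f=F^{k-1}\bar F^k$ in (14) and integrate against $\varphi(z)$. By (7) and $1-|z|^2=\kappa+O(r)$, the left side becomes $n^{3/2}\kappa\,\mathbb E|F|^{2k}+O_*(n)$. Dividing by $n^{3/2}\kappa$,
$$\mathbb E|F|^{2k}\le C_kK^{-2}\,\mathbb E\big[|F|^{2k-2}\langle M\rangle\big]+O_*(n^{-1/2}).$$
Hölder's inequality and Lemma 6 now yield $\|F\|_{2k}\le C_kK^{-1/2}+o(1)$.

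Finally,
$$n^{-1/2}|\nabla(u*\phi_r)(z_0)|\le2|F|+C\ell^{-1}\langle u_\eta-u\rangle .$$
By Lemma 6, the right side has $L^{2k}$ norm at most $C_k(K^{-1/2}+K/\ell)+o(1)$. Since $K=\ell^{2/3}$, Theorem 2 follows. ∎

## 4. From the field to transport

Fix $1\le p<\infty$. We use the following standard estimate. Let $\alpha,\beta$ be measures of equal mass on a closed disc or square $\Lambda$, with $\beta\ge b\,\mathrm{Leb}|_\Lambda$. Suppose that $\alpha-\beta=\operatorname{div}J$ as distributions on $\mathbb C$, with $J$ supported in $\Lambda$. Then
$$W_p(\alpha,\beta)\le p\,b^{1/p-1}\|J\|_{L^p}.\tag{16}$$
For $p=1$ this is Kantorovich duality. For $p>1$, the curve $\rho_s=(1-s)\alpha+s\beta$ solves the continuity equation with flux $J$. Its velocity has $L^p(\rho_s)$ norm at most $(bs)^{1/p-1}\|J\|_p$, and we integrate over $s$ using [AGS, Theorem 8.3.1].

With $r=\ell/\sqrt n$, put
$$w_n=\sqrt n\,W_p(\mu_n,\nu),\quad w_{n,\ell}=\sqrt n\,W_p(\mu_n*\phi_r,\nu),\quad\Gamma_{n,\ell}=n^{-1/2}\|\nabla(u*\phi_r)\|_{L^p(2\mathbb D)}.$$

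**Proposition 7.** *For each fixed $\ell\ge1$:*

(a) $\limsup_n\mathbb E\,\Gamma_{n,\ell}^p\le C_p\ell^{-p/3}$;

(b) $w_{n,\ell}\le C_p\Gamma_{n,\ell}+n^{-1/(5p)}$ *w.o.p.*

*Consequently,*
$$\limsup_n\mathbb E\,w_{n,\ell}^p\le C_p\ell^{-p/3}.\tag{17}$$

*Proof.* By (1) and Young's inequality, for every finite $q\ge1$ and $0<\rho\le1$,
$$\|\nabla(u*\phi_\rho)\|_{L^q(2\mathbb D)}\prec\rho^{-1}.\tag{18}$$

(a) Theorem 2, with $2k\ge p$, bounds the contribution of $\Omega$. The rest of the disc $|z|\le1+n^{-\delta}$ has area $O(n^{-\delta})$. It contributes $o(1)$ by Cauchy–Schwarz and (18) with $q=2p$.

Outside that disc, (B) and the mean value property give $u*\phi_r=u*\phi_{n^{-1/4}}$ w.o.p. By (18), this region also contributes $o(1)$.

(b) We fold the exterior of $\mathbb D$ into $\mathbb D$. Let $\iota(z)=1/\bar z$, and let $\Pi$ be the identity on $\mathbb D$ and $\iota$ outside it. Set
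$$h=\frac{u*\phi_r}{4\pi n},\qquad\alpha=\Pi_\#(\mu_n*\phi_r),\qquad\beta=\Pi_\#(\nu*\phi_r).$$
We have $\nabla h=O(|z|^{-2})$ at infinity. For smooth $\psi$, conformal invariance of the Dirichlet integral gives
$$\int\psi\,d(\alpha-\beta)=-\int_{\mathbb C}\nabla(\psi\circ\Pi)\cdot\nabla h=-\int_{\mathbb D}\nabla\psi\cdot\nabla(h+h\circ\iota).$$
Also $\beta\ge\frac1{3\pi}\mathrm{Leb}|_{\mathbb D}$ when $r\le1$. So (16) applies with $J=1_{\mathbb D}\nabla(h+h\circ\iota)$.

By (B), w.o.p. the function $u\circ\iota$ is harmonic in $|z|<4/5$ and equals $4\pi n\,h\circ\iota$ on $\frac12\mathbb D$. Its gradient on $\frac12\mathbb D$ is then at most $C\|u\|_{L^1(3\mathbb D)}$. Therefore, w.o.p.,
$$\sqrt n\,W_p(\alpha,\beta)\le C_p\Gamma_{n,\ell}+C_pn^{-1/2}\|u\|_{L^1(3\mathbb D)}.$$

The radial probability measures $\beta$ and $\nu$ agree on $|z|<1-r$. Radial transport gives $W_p^p(\beta,\nu)\le2r^{p+1}$.

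Take a cutoff $0\le\psi\le1$ that equals $1$ on $|z|\le1-2n^{-1/4}$, vanishes on $|z|\ge1-n^{-1/4}$, and satisfies $|\Delta\psi|\le Cn^{1/2}$. Testing $\Delta u=4\pi n(\mu_n-\nu)$ against $\psi$ and using (1) gives $\mu_n(|z|>1-r)\prec n^{-1/4}$. By (B),
$$W_p^p(\mu_n*\phi_r,\alpha)\le2^p\big((\varrho-1)_++r\big)^p\,\mu_n(|z|>1-r)\prec n^{-p/2-1/4}.$$
The triangle inequality proves (b).

For (17), use $w_{n,\ell}\le\sqrt n\,(1+r+\|X\|)$ on the exceptional event in (b). ∎

Since $w_n\le w_{n,1}+1$ and $W_p\le W_q$ for $p\le q$, applying (17) with all exponents gives
$$\sup_n\mathbb E\,w_n^q<\infty\qquad\text{for all }p,q<\infty.\tag{19}$$
This establishes the optimal order. It remains to identify the limit.

## 5. Identification of the limit

Let $\xi_n=\sum_i\delta_{\sqrt n\lambda_i}$, and let $\mathsf m_n$ be the restriction of $\mathsf m$ to $\sqrt n\,\mathbb D$. Both have mass $n$, and
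$$w_n=n^{-1/p}W_p(\xi_n,\mathsf m_n),\qquad w_{n,\ell}=n^{-1/p}W_p(\xi_n*\phi_\ell,\mathsf m_n).$$
The *empirical field* of $\xi_n$ is the following probability measure on $\mathcal N$:
$$\mathcal P_n=\frac1n\int\delta_{\xi_n-x}\,\mathsf m_n(dx).$$

**Proposition 8.** *Let $\xi_n$ be deterministic $n$-point configurations, with $n\to\infty$ along some sequence. Suppose that $\mathcal P_n$ converges weakly to the law of $\mathcal G$. Then:*

(a) $\liminf w_n\ge c_p$.

(b) *If $c_p<\infty$ and $\gamma>0$, then $\limsup_n(w_n-2w_{n,\ell})\le c_p+\gamma$ for all $\ell\ge\ell_0(p,\gamma)$.*

*Proof of (a).* We may assume that $w_n$ converges to a finite limit. Sample $(x,y)$ from an optimal coupling of $\mathsf m_n/n$ and $\xi_n/n$. Put $\omega_n=\xi_n-x$ and $v_n=y-x$.

Along a subsequence, $(\omega_n,v_n)$ converges in law to a pair $(\mathcal G,v)$ with $\mathbb E|v|^p\le\lim w_n^p$. Let $\sigma$ be the conditional law of $v$ given $\mathcal G$. It suffices to show that $\sigma$ is balanced.

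Let $F\ge0$ be bounded and continuous on $\mathcal N$, and let $0\le g\in C_c(\mathbb C)$. By stationarity and a change of variables,
$$\begin{aligned}\mathbb E\big[F(\mathcal G)\,\mathcal G^\sigma(g)\big]&=\int g(a)\,\mathbb EF(\mathcal G-v+a)\,\mathsf m(da)\\&=\lim_n\frac1n\sum_{y\in\xi_n}\int g(a)F(\xi_n-y+a)\,\mathsf m(da)\\&=\lim_n\frac1n\int_{\mathbb C}F(\xi_n-x)\,(\xi_n-x)(g)\,\mathsf m(dx)\\&\ge\liminf_n\int F(\omega)\,\omega(g)\,d\mathcal P_n\ \ge\ \mathbb E\big[F(\mathcal G)\,\mathcal G(g)\big].\end{aligned}$$
Hence $\mathcal G^\sigma(g)\ge\mathcal G(g)$ almost surely. Both sides have mean $\mathsf m(g)$, so they are equal. Taking $g$ in a countable determining family shows that $\sigma$ is balanced. ∎

*Proof of (b).* Choose a balanced $\sigma$ with $c:=(\mathbb E\int|v|^p\sigma_{\mathcal G}(dv))^{1/p}<c_p+\gamma$. The reflected kernel $\sigma'_\omega(E)=\sigma_{-\omega}(-E)$ is also balanced and has the same cost. Replacing $\sigma$ by $\frac12(\sigma+\sigma')$, we may assume that the drift
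$$d(\omega)=\int v\,\sigma_\omega(dv)\quad\text{satisfies}\quad\mathbb E\,d(\mathcal G)=0.$$
Fix $\varepsilon>0$ with $\varepsilon^{1/p}\le\frac12$ and $c/(1-\varepsilon^{1/p})<c_p+\gamma$.

We identify densities with measures. Let $\beta_\ell$ be the uniform probability density on $[-\ell,\ell]^2$, and define the local cost
$$\Psi_\ell(\omega)=W_p^p\Big(\chi_\ell\,\omega+\tfrac\varepsilon\pi\beta_\ell,\ \ \omega(\chi_\ell)\,\chi_\ell+\tfrac\varepsilon\pi\beta_\ell\Big).$$
This function is continuous on $\mathcal N$, and $0\le\Psi_\ell(\omega)\le\ell^p\omega(\chi_\ell)$.

**Step 1: reduction to the local cost.** Since $\int_{\mathbb C}(\xi_n-a)(\chi_\ell)\,d^2a=n$, we have $\int\omega(\chi_\ell)\,d\mathcal P_n\le1/\pi=\mathbb E\,\mathcal G(\chi_\ell)$. By Fatou's lemma, these means converge to $1/\pi$. Thus $\omega(\chi_\ell)$ is uniformly integrable under the $\mathcal P_n$, and
$$\int\Psi_\ell\,d\mathcal P_n\to\mathbb E\Psi_\ell(\mathcal G),\qquad\int_{|a|>\sqrt n}(\xi_n-a)(\chi_\ell)\,d^2a=o(n).$$

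For every $a\in\mathbb C$, transport $\chi_\ell(\cdot-a)\,\xi_n$ to the multiple of $\chi_\ell(\cdot-a)$ having the same mass. For $|a|\le\sqrt n$, first add $\frac\varepsilon\pi\beta_\ell(\cdot-a)$ to both measures, so that the cost is $\Psi_\ell(\xi_n-a)$. For other $a$, the cost is at most $\ell^p(\xi_n-a)(\chi_\ell)$.

Integrate over $a$, using subadditivity of $W_p^p$ and $\chi_\ell*\chi_\ell=\phi_\ell$. With $\mathsf m_n'=\mathsf m_n*\beta_\ell$, we obtain
$$W_p^p\big(\xi_n+\varepsilon\mathsf m_n',\ \xi_n*\phi_\ell+\varepsilon\mathsf m_n'\big)\le\pi n\,\mathbb E\Psi_\ell(\mathcal G)+o(n).$$

We also have $W_p^p(\mathsf m_n,\mathsf m_n')=o(n)$. Indeed, the part of the coupling $\mathsf m_n(dx)\beta_\ell(y-x)\,d^2y$ with both ends in $\sqrt n\,\mathbb D$ is symmetric, so that mass can stay in place. The remaining mass is $O(\ell\sqrt n)$ and moves by $O(\ell)$.

Apply the triangle inequality along the chain
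$$(1+\varepsilon)\xi_n,\qquad\xi_n+\varepsilon\mathsf m_n',\qquad\xi_n*\phi_\ell+\varepsilon\mathsf m_n',\qquad(1+\varepsilon)\mathsf m_n .$$
It gives
$$w_n\le\varepsilon^{1/p}w_n+\big(\pi\,\mathbb E\Psi_\ell(\mathcal G)\big)^{1/p}+w_{n,\ell}+o(1).$$
It therefore suffices to prove
$$\limsup_{\ell\to\infty}\pi\,\mathbb E\Psi_\ell(\mathcal G)\le c^p.\tag{20}$$

**Step 2: transport by the kernel.** Since $\sigma$ is balanced, $\chi_\ell\,\mathcal G$ is the image of $\chi_\ell(x+v)\,\sigma_{\mathcal G-x}(dv)\,\mathsf m(dx)$ under $(x,v)\mapsto x+v$.

If $|v|\le\ell/2$, move the corresponding mass from $x+v$ back to $x$. Otherwise spread it according to $\chi_\ell$, which moves it by at most $\ell\le2|v|$. By stationarity, the expected cost is at most
$$\frac1\pi\,\mathbb E\int|v|^p\big(1+2^p1_{|v|>\ell/2}\big)\,\sigma_{\mathcal G}(dv)=\frac{c^p}\pi+o(1)\qquad(\ell\to\infty).$$
The resulting density $h$ is supported in $\ell\mathbb D$ and satisfies
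$$h-\mathcal G(\chi_\ell)\chi_\ell=h_0-\Big(\int h_0\Big)\chi_\ell,\qquad h_0(x)=\frac1\pi\int_{|v|\le\ell/2}\chi_\ell(x+v)\,\sigma_{\mathcal G-x}(dv).$$

**Step 3: the remaining discrepancy.** On $\Lambda=[-1,1]^2$, define $g_\ell$ by $\pi h_0(\ell x)=\ell^{-2}\chi(x)+\ell^{-3}g_\ell(x)$. Taylor's formula gives
$$g_\ell(x)=\nabla\chi(x)\cdot d(\mathcal G-\ell x)+O\Big(\int\min\big(|v|,|v|^2/\ell\big)\,\sigma_{\mathcal G-\ell x}(dv)\Big).$$
The error tends to zero in $L^p(\mathbb P\otimes\mathrm{Leb}|_\Lambda)$ by dominated convergence.

Put $\tilde g_\ell=g_\ell-(\int g_\ell)\chi$. This function has integral zero and is bounded in $L^p(\mathbb P\otimes\mathrm{Leb}|_\Lambda)$, uniformly in $\ell$. Since $\mathbb E\,d(\mathcal G)=0$, the mean ergodic theorem shows that its integral over any fixed subsquare tends to zero in $L^p(\mathbb P)$.

A function $f$ of integral zero on a square of side $s$ is the divergence of a field supported in that square, with $L^p$ norm at most $3s\|f\|_p$. For the square $[0,s]^2$, let $\bar f(x_2)$ be the horizontal average of $f$, and take
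$$\Big(\int_0^{x_1}\big(f(a,x_2)-\bar f(x_2)\big)\,da,\ \ \int_0^{x_2}\bar f(a)\,da\Big).$$

Partition $\Lambda$ into squares of side $s$, and let $\tilde g_\ell^{\,s}$ be the piecewise average of $\tilde g_\ell$. Apply the construction to $\tilde g_\ell-\tilde g_\ell^{\,s}$ on each small square, and to $\tilde g_\ell^{\,s}$ on $\Lambda$. We obtain $\tilde g_\ell=\operatorname{div}J_\ell$ with
$$\|J_\ell\|_p\le6s\|\tilde g_\ell\|_p+6\|\tilde g_\ell^{\,s}\|_p .$$
Letting $s\to0$ slowly enough as $\ell\to\infty$ gives $\mathbb E\|J_\ell\|_p^p\to0$.

Now $h-\mathcal G(\chi_\ell)\chi_\ell$ is the divergence of $\pi^{-1}\ell^{-2}J_\ell(\cdot/\ell)$. Apply (16) with $b=\varepsilon/(4\pi\ell^2)$. The powers of $\ell$ cancel, and
$$W_p\Big(h+\tfrac\varepsilon\pi\beta_\ell,\ \mathcal G(\chi_\ell)\chi_\ell+\tfrac\varepsilon\pi\beta_\ell\Big)\le C_{p,\varepsilon}\|J_\ell\|_p .$$
Together with Step 2 and Minkowski's inequality, this proves (20). ∎

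## 6. Proof of Theorem 1

**Convergence in $L^q$.** By (F) and dominated convergence, $\mathbb E\mathcal P_n$ converges to the law of $\mathcal G$. In particular, the random measures $\mathcal P_n$ are tight.

A fixed translation changes $\mathcal P_n$ by $O(n^{-1/2})$ in total variation. So every subsequential limit in distribution is a random stationary law whose mean is the law of $\mathcal G$. An ergodic law is extreme among stationary laws. Hence $\mathcal P_n$ converges to the law of $\mathcal G$ in probability.

Apply Proposition 8 along almost surely convergent subsequences. Part (a) and (19) show that $c_p<\infty$, and that $\mathbb P(w_n<c_p-\gamma)\to0$ for every $\gamma>0$. Part (b) and (17) give, for all large $\ell$,
$$\limsup_n\mathbb P(w_n>c_p+4\gamma)\le\limsup_n\mathbb P(w_{n,\ell}>\gamma)\le C_p\gamma^{-p}\ell^{-p/3}.$$
Letting $\ell\to\infty$ shows that $w_n\to c_p$ in probability. By (19), the convergence holds in every $L^q$. Positivity of $c_p$ was shown in Section 1.

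**Almost sure convergence for the complex Ginibre ensemble.** The eigenvalues now form a determinantal process with Hermitian kernel. By Pemantle and Peres [PP, Theorem 3.5], a functional $f$ that changes by at most $1$ when a point is added or removed satisfies
$$\mathbb P(|f-\mathbb Ef|\ge a)\le6\exp\Big(-\frac{a^2}{16(a+2n)}\Big).$$
By Borel–Cantelli, $f_n-\mathbb Ef_n\to0$ almost surely whenever one point changes $f_n$ by $O(n^{-4/5})$.

This applies to $f_n=\int e^{-\omega(g)}d\mathcal P_n$ for $0\le g\in C_c(\mathbb C)$, where the change is $O(1/n)$. A countable family of such functionals determines weak convergence. So $\mathcal P_n$ converges almost surely to the law of $\mathcal G$.

Next fix $\ell$, and put $r=\ell/\sqrt n$, $\rho=n^{-9/20}$, and
$$H=n^{-1/2}\nabla\big(u*(\phi_r-\phi_\rho)\big),\qquad f_n=\int_{2\mathbb D}\min\big(|H|^p,n^{1/10}\big).$$
By the mean value property, $\log|\cdot|*(\phi_r-\phi_\rho)$ is supported in $\rho\mathbb D$. Thus $H(z)$ depends only on the eigenvalues within distance $\rho$ of $z$. One point therefore changes $f_n$ by at most $\pi\rho^2n^{1/10}=\pi n^{-4/5}$.

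By (18), with all norms taken on $2\mathbb D$,
$$\|H\|_{2p}\prec1,\qquad\Gamma_{n,\ell}-\|H\|_p\prec n^{-1/20},\qquad0\le\|H\|_p^p-f_n\le n^{-1/10}\|H\|_{2p}^{2p}.$$
Hence $\Gamma_{n,\ell}^p-f_n\prec n^{-1/20}$, and so $\Gamma_{n,\ell}^p-\mathbb E\Gamma_{n,\ell}^p\to0$ almost surely.

By Proposition 7, almost surely $\limsup_nw_{n,\ell}\le C_p\ell^{-1/3}$ for every integer $\ell\ge1$. Proposition 8 now gives $w_n\to c_p$ almost surely. ∎
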